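\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{ex}[subsection]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
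\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\RH}{RH}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Characteristic varieties and logarithmic volume forms]
{Non-abelian characteristic varieties and logarithmic volume forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a global structure theorem for the cohomology jump loci of local systems of arbitrary rank on a smooth quasi-projective complex variety $M$, with no restriction on the monodromy at infinity. Once the eigenvalues of the local monodromies are ordered, the normalization of each irreducible component is a log Calabi-Yau variety. It maps onto a torsion translated torus of eigenvalues, with a local section through every point, see Theorem (3.1). As a first application, all the components of the characteristic varieties of $M$, and in particular of its character varieties, are rationally connected. As a second one, the eigenvalues which occur at infinity form a finite union of torsion translated subtori, see Corollaries (1.1) and (8.1).
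\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth connected quasi-projective complex variety. The points of the affine variety
$$\T_r(M)=\Hom(\pi_1(M),\GL_r(\C))/\!/\GL_r(\C)$$
are the semisimple local systems of rank $r$ on $M$. The {\em characteristic varieties} in rank $r$ are the Zariski closed subsets
\begin{equation}
\V^j_k(M,r)=\{\LL\in\T_r(M)\mid \dim H^j(M,\LL)\ge k\},
\end{equation}
taken with their reduced structure. The value $k=0$ gives the whole character variety.

For $r=1$, their components are torsion translates of subtori. This is due to Green and Lazarsfeld \cite{GL} and Simpson \cite{Si2} when $M$ is projective. The open case is harder. Arapura \cite{A} obtained translated subtori for $j=1$, or for $H^1(M,\Q)$ pure. Dimca \cite{Di} studied these tori by means of logarithmic 1-forms and asked whether the two assumptions can be dropped. The general case was settled by Budur and Wang \cite{BW1}.

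For $r>1$ there is no group law, and it is not even clear what should replace this statement. There are local results, see \cite{DP}. There are also arithmetic and Hodge theoretic ones, such as the density of the points with quasi-unipotent local monodromy, see \cite{BW2}, \cite{BBT}. The closest global result known to us is the recent classification of the components for $r=2$ and $M$ projective, due to Tran \cite{T}.

\medskip

Now an irreducible closed subvariety of a torus is a translated subtorus exactly when its logarithmic Kodaira dimension is zero, see \cite{Ka}. This condition makes sense in any rank. Our main result, Theorem \ref{main}, shows that it always holds in a strong form. Order the eigenvalues of the local monodromies at infinity, take a component of the resulting finite cover of $\V^j_k(M,r)$, and let $Z$ be its normalization. Then $Z$ is {\it log Calabi-Yau}: it has a log canonical compactification $(\overline Z,B)$ with $K_{\overline Z}+B\sim0$.

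When $M$ is a curve and $k=0$, statements of this type form a well known folklore conjecture. It was studied for $\mathrm{SL}_2$ by Whang \cite{W} and by Arg\"uz and Bousseau \cite{AB}. Su \cite{Su} has recently proved it for punctured curves and all reductive groups, with fixed generic local monodromy. We consider only $\GL_r$, but we allow any dimension, any jump locus, and variable local monodromy.

\medskip

Since the local monodromy varies, $Z$ may have odd dimension and harmonic metrics usually have infinite energy. We therefore regard $Z$ as fibered over the space $S$ of eigenvalues, and use two different arguments.

Over a torsion point of $S$, the energy of the harmonic metric grows like the square of a logarithm, and satisfies a Monge-Amp\`ere inequality. The maximum principle then bounds the logarithmic plurigenera of the fiber, see Proposition \ref{liouville}. Behind this step are Hitchin's observation that the energy is a K\"ahler potential \cite{H} and Verbitsky's trianalytic subvarieties \cite{V}.

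To control {\it all} the fibers we pass to logarithmic connections. There a fiber of $Z\to S$ is repeated over a whole lattice of residues, inside a single algebraic family. A lattice is Zariski dense, so every fiber is covered by a general member of this family, see Proposition \ref{sections}. The comparison of the two algebraic structures goes back to Simpson \cite{Si2}, see also \cite{BW2}, \cite{BBT}.

\medskip

The following consequences can be stated without further notation.

\begin{cor}\label{cintro}
Let $M$ be a smooth connected quasi-projective variety and let $W_0$ be an irreducible component of some $\V^j_k(M,r)$.

\noindent (i) The smooth projective models of $W_0$ are rationally connected.

\noindent (ii) For any morphism from the normalization of $W_0$ to a semi-abelian variety, the closure of the image is a translate of an algebraic torus. In particular, there is no non-constant morphism from this normalization to a smooth curve of negative Euler characteristic.
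\end{cor}

\section{Preliminary facts}

\begin{definition}
A rational $q$-canonical form $\eta$ on an irreducible variety is {\it logarithmic} if $\ord_v\eta\ge -q$ for every divisorial valuation $v$ of the function field. Equivalently, $\eta$ is a section of $q(K_X+\Delta)$ for some smooth projective model $X$ and some simple normal crossing divisor $\Delta\subset X$.
\end{definition}

If $v'$ extends $v$ to a finite extension, with ramification index $e$, then
\begin{equation}\label{ram}
\ord_{v'}\eta+q=e(\ord_v\eta+q).
\end{equation}
So the property of being logarithmic may be tested on a finite extension. It is inherited by residues along the strata of $\Delta$.

A Hermitian metric $h$ on a flat bundle splits the flat connection as $\DD=\nabla+\Psi$, with $\nabla$ unitary and $\Psi$ self-adjoint. We write $\Psi=\theta+\theta^\dagger$, with $\theta$ of type $(1,0)$. On a curve, the {\it energy} of $h$ is $\|\Psi\|^2$, where $\|\cdot\|$ is the conformally invariant $L^2$-norm on 1-forms. We say that $h$ is {\it canonical} if it is a tame purely imaginary pluriharmonic metric in the sense of \cite{Mo1}. We need the following results of Simpson \cite{Si1} and Mochizuki \cite{Mo1}, \cite{Mo2}.

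\begin{thm}\label{harm}
Let $\LL$ be a local system on $M$ with quasi-unipotent local monodromy.

\noindent (i) $\LL$ has a canonical metric if and only if it is semisimple. This metric is unique up to flat automorphisms, and its restriction to a smooth algebraic curve in $M$ is canonical.

\noindent (ii) Let $h$ be canonical and $|\lambda|=1$. Then $\nabla+\lambda^{-1}\theta+\lambda\theta^\dagger$ defines a local system $\LL_\lambda$, for which $h$ is canonical. The local monodromies of $\LL_\lambda$ are conjugate to those of $\LL$.

\noindent (iii) One has $\dim H^j(M,\LL_\lambda)=\dim H^j(M,\LL)$ for all $j$.

\noindent (iv) If $M$ is a curve, a harmonic metric on $\LL$ is canonical if and only if its energy is finite.
\end{thm}

In this situation the residues of $\theta$ are nilpotent. Claim (iii) expresses the fact that the direct image to a point of the associated mixed twistor $\mathcal D$-module is a vector bundle on the $\lambda$-line, with fibers $H^j(M,\LL_\lambda)$, see \cite{Mo2} and the account in \cite{BBT}. In (iv), one implication is Simpson's estimate $|\theta|\le C|dz|/|z\log|z||$. Conversely, finite energy forces the $i$-th coefficient of the characteristic polynomial of $\theta$ to have poles of order $<i$.

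Near a puncture $z=0$ we set $y=-\log|z|$ and use the flat metric of a half-cylinder. We fix cut-off functions $\chi_N$, equal to $1$ for $y\le N$ and to $0$ for $y\ge2N$, with $|d\chi_N|\le C/y$. Thus $\|\xi\,d\chi_N\|\to0$ whenever $|\xi|/y$ is square integrable. By Hardy's inequality, this applies if $|\xi|$ has finite Dirichlet integral.

The next result is the $L^2$ Poincar\'e lemma of \cite{JYZ}, see also \cite{Sa}. It is stated there for unipotent monodromy, and our case follows by averaging on a local cyclic cover.

\begin{thm}\label{poincare}
Consider a flat bundle on a curve, with quasi-unipotent local monodromy and a canonical metric. Near a puncture, any closed $L^2$ one-form with values in this bundle is of the form $\DD\xi$, with $|\xi|/y$ square integrable.
\end{thm}

Finally we recall a theorem of Gau and Lipman \cite{GaL}.

\begin{thm}\label{gl}
Let $\varphi$ be a germ of homeomorphism of $(\C^N,0)$ such that $\varphi$ and $\varphi^{-1}$ are real differentiable at $0$. If $\varphi$ maps a reduced complex analytic germ onto another one, then the two germs have the same multiplicity. In particular, if one is smooth, so is the other.
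\end{thm}

\section{The main result}\label{smain}

Let $X$ be a good compactification of $M$, with boundary $D=D_1\cup\dots\cup D_m$. Let
$$\widetilde\V^j_k(M,r)\subset\V^j_k(M,r)\times(\C^*)^{rm}$$
be the set of pairs $(\LL,t)$ such that $(t_{i1},\dots,t_{ir})$ lists the eigenvalues of the monodromy of $\LL$ about $D_i$, for each $i$. Its quotient by the group permuting the entries of these lists is $\V^j_k(M,r)$. For $r=1$ the two varieties coincide.

\begin{thm}\label{main}
Let $M$ be a smooth connected quasi-projective complex variety. Let $Z$ be the normalization of an irreducible component of $\widetilde\V^j_k(M,r)$ and let $\tau:Z\to(\C^*)^{rm}$ be the projection. Then the following hold.

\noindent (i) The image $S=\tau(Z)$ is a torsion translate of a subtorus, and $\tau:Z\to S$ has a local holomorphic section through every point of $Z$. The integer $\dim Z-\dim S$ is even. If it is zero, then $\tau:Z\to S$ is finite and \'etale.

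\noindent (ii) $Z$ has canonical singularities, and its smooth part $Z_{\rm reg}$ carries a nowhere vanishing logarithmic form $\Omega$ of top degree. Any logarithmic $q$-canonical form which is regular on $Z_{\rm reg}$ is a constant multiple of $\Omega^q$.

\noindent (iii) There is a normal, projective, rationally connected variety $\overline Z$ and a reduced divisor $B$ on it such that $Z=\overline Z\setminus B$, the pair $(\overline Z,B)$ is log canonical, and $K_{\overline Z}+B\sim0$.
\end{thm}

\begin{ex}
The eigenvalues have to be ordered. Indeed $\T_r(\C^*)=\C^{r-1}\times\C^*$ has no non-zero regular logarithmic top form for $r>1$, while the corresponding $Z$ is $(\C^*)^r$.
\end{ex}

The proof is completed in Section \ref{svol}. We start with a reduction.

The statement depends only on the topology of the pair $(X,D)$. By spreading out and specializing, we may assume that this pair is defined over $\Qb$. Choose a general complete intersection curve $C\subset X$ over $\Qb$, with $C=X$ if $M$ is a curve. Let $P$ consist of $C\cap D$ and one more $\Qb$-point, and put $C^\circ=C\setminus P$. By the Lefschetz theorem, $\pi_1(C^\circ)\to\pi_1(M)$ is onto. Hence $\V=\V^j_k(M,r)$ is a closed subset of $\T_r(C^\circ)$.

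Let $Z_0$ be the variety considered in Theorem \ref{main}, and $W_0$ the component of $\V$ under it. Let $r_1,\dots,r_e$ be the ranks of the simple summands of a general member of $W_0$. Define $\NN$ as the variety of tuples
$$x=(\LL_1,\dots,\LL_e,t),\qquad \LL_a\in\T_{r_a}(C^\circ),$$
where $t\in T=(\C^*)^{r|P|}$ lists the eigenvalues of each $\LL_a$ at each $p\in P$. The direct sum map $\NN\to\T_r(C^\circ)$ is finite. Let $\Sigma\subset\NN$ be the preimage of $\V$, and let $W$ be a component of $\Sigma$ which maps onto $W_0$. At a general point of $W$, all the $\LL_a$ are simple.

{\it Until the last step of the proof, $Z$ denotes the normalization of $W$}, $\tau:Z\to T$ the projection, and $S$ the closure of its image. We prove (i) and (ii) for this $Z$ and then descend to $Z_0$. A subscript $t$ denotes the fiber over $t\in T$.

Let $\CC$ be a choice of conjugacy classes for all the local monodromies, with eigenvalues $t$. The tuples of {\it simple} local systems with these classes form a smooth locally closed subvariety $\NN(\CC)\subset\NN_t$. Set $\g=\oplus_a\End\LL_a$. The tangent space to $\NN(\CC)$ is the image of $H^1_c(C^\circ,\g)$ in $H^1(C^\circ,\g)$. It carries the Goldman form \cite{Go}
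$$\omega([a],[b])=\int_{C^\circ}\tr(a\wedge b),$$
where $a$ and $b$ are closed and $a$ has compact support.

\section{Relation to harmonic metrics}

In this section $t\in T$ is a torsion point. By Theorem \ref{harm}, the circle acts on $\NN_t$ by $x\mapsto x_\lambda$, and this action preserves $\Sigma_t$ and each $\NN(\CC)$. A subset preserved by it will be called {\it invariant}. Let $E(x)$ be the sum of the energies of the canonical metrics on the $\LL_a$. Put $\ell(x)=\log(2+|x|)$ for some closed embedding of $\NN_t$ in an affine space. In estimates, $c$ and $C$ denote positive constants.

We write $\langle\,,\rangle$ for the real part of the pointwise Hermitian product, and $A^+=(A+A^\dagger)/2$. If $s$ is self-adjoint and $\Psi_v$ corresponds to the metric $he^{vs}$, then the formula $\Psi=-\frac12h^{-1}dh$, valid in a flat frame, gives $\frac{d}{dv}\Psi_v=-\frac12(\DD s)^{\dagger_v}$. Hence
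\begin{equation}\label{convex}
\frac{d}{dv}|\Psi_v|_v^2=-\langle\Psi_v,\DD s\rangle_v,\qquad
\frac{d}{dv}\langle\Psi_v,\DD s\rangle_v=-\frac12|\DD s|_v^2 .
\end{equation}

\begin{lem}\label{energy}
(i) The canonical metric has minimal energy.

\noindent (ii) One has $\ell(x)^2\le C(1+E(x))$. If $\rho$ is a semisimple representation giving $x$, and $\|\rho\|$ is the largest norm of the images of a fixed symmetric generating set, then $E(x)\le C(1+\log\|\rho\|)^2$.

\noindent (iii) On $\NN_t$, the function $E$ is lower semicontinuous and the circle action is continuous.
\end{lem}

\proof
(i) Let $h$ be canonical and let $he^s$ have finite energy. Then $|s|$ has finite Dirichlet integral. By harmonicity, $\int\chi_N\langle\Psi,\DD s\rangle=-\int\langle\Psi,s\,d\chi_N\rangle$, and this tends to $0$. On the other hand $|\Psi_1|_1^2\ge|\Psi|^2-\langle\Psi,\DD s\rangle$ by \eqref{convex}.

(ii) Metrics are equivariant maps to a symmetric space of non-positive curvature. The Bochner inequality gives $|\Psi|\le C\sqrt{E(x)}$ on any fixed compact set. So $\log\|\rho\|\le C\sqrt{E(x)}$ in a frame which is orthonormal at the base point. This gives the first bound.

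For the second one we construct a competitor. Make the monodromy $b$ at a puncture upper triangular in a basis $(e_i)$ which is orthonormal for the standard metric. For $y\ge1$, let $h_y$ be the metric for which the $e_i$ are orthogonal, of length $(\|b\|y)^i$. The diagonal entries of $b$ have modulus $1$. Therefore both the speed of $y\mapsto h_y$ and the distance from $h_y$ to $b\cdot h_y$ are at most $C/y$. Joining $h_y$ to $b\cdot h_y$ by geodesics gives a metric of uniformly bounded energy on the cusp. Moreover $h_1$ is at distance at most $C(1+\log\|\rho\|)$ from the standard metric. Triangulate the remaining compact surface and extend by geodesic coning. The Lipschitz constant there is at most $C(1+\log\|\rho\|)$, and we conclude by (i).

(iii) Let $x_i\to x$. By Kempf-Ness theory the $x_i$ are given by a bounded sequence of semisimple representations, so $E(x_i)$ is bounded. Use frames which are orthonormal at the base point. By the Bochner inequality and elliptic regularity, a subsequence of the representations and of the harmonic maps converges, smoothly on compact sets. The limit is a harmonic metric on a local system with semisimplification $x$. By Fatou's lemma its energy is at most the lower limit of the $E(x_i)$ along the subsequence. By Theorem \ref{harm}, this local system is semisimple and the metric is the canonical one. Both claims follow.
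\endproof

Fix $x\in\NN(\CC)$, with flat connection $\DD$ and canonical metric $h$. For $u\in T_x\NN(\CC)$, take the $L^2$-closure of the set of compactly supported closed forms representing $u$, and let $a(u)$ be its element of least norm. The form $a(u)$ is linear in $u$, it is closed and coclosed, and it represents $u$. So $\|u\|=\|a(u)\|$ is a Hermitian norm.

Use $u$ as a holomorphic coordinate on $\NN(\CC)$ near $x$. The conjugacy classes being fixed, the nearby points are given by flat connections
$$\DD_u=\DD+A(u),$$
where $A(u)$ is holomorphic in $u$ and supported in a fixed compact set, and $A(0)=0$. Let $A_1(u)$ be its linear part. We may apply a gauge transformation $\exp\xi(u)$, with $\xi(u)$ linear in $u$ and flat near $P$. In this way $A_1$ can be made equal to any linear family of compactly supported closed representatives. So, given $0<\ep<1$, we may assume
\begin{equation}\label{approx}
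\|A_1(u)-a(u)\|\le\ep\|u\|.
\end{equation}

\begin{lem}\label{diff}
Let $\Psi(u)$ be the self-adjoint part of $\DD_u$ for its own canonical metric. Then $\Psi(u)\to\Psi$ uniformly on compact sets as $u\to0$, and
$$\|\Psi(u)-\Psi-a(u)^+\|\le C\ep\|u\|$$
for $u$ small enough, with $C$ independent of $\ep$.
\end{lem}

\proof
Write the canonical metric of $\DD_u$ as $he^s$. Normalize it so that, on each $\LL_a$, the mean of $\tr s$ over a fixed disc is zero. The projective linear group acts properly on simple representations. So the proof of Lemma \ref{energy} (iii) shows that $s\to0$ smoothly on compact sets. Off the support of $A=A(u)$, the function $|s|$ is the distance between two harmonic maps. It is therefore subharmonic, with finite Dirichlet integral. On a half-cylinder, such a function is bounded by its maximum on the boundary. Hence $\sup|s|\le1$ for $u$ small.

Integrate the second formula in \eqref{convex}, for $\DD_u$, over $0\le v\le1$. This gives pointwise
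$$c|\DD_us|^2\le\langle\Psi+A^+,\DD_us\rangle-\langle\Psi(u),\DD_us\rangle_1 ,$$
so $\DD_us\in L^2$. Using the cut-offs $\chi_N$, the harmonicity of the two metrics and the fact that $a(u)$ is coclosed, we get
$$\int\langle\Psi(u),\DD_us\rangle_1=\int\langle\Psi,\DD s\rangle=\int\langle a(u),\DD s\rangle=0 .$$
Separating self-adjoint and skew-adjoint parts, one checks the identity
$$\langle\Psi,[A,s]\rangle+\langle A^+,\DD s\rangle=\langle A,\DD s\rangle.$$
It follows that
$$c\|\DD_us\|^2\le\int\langle A-a(u),\DD s\rangle+\int\langle A^+,[A,s]\rangle .$$
The $\LL_a$ being simple, the Poincar\'e inequality bounds the $L^2$-norm of $s$ on the support of $A$ by $C_\ep\|\DD s\|$. So the right hand side is at most $(\ep\|u\|+C_\ep\|u\|^2)\|\DD s\|$, and $\|\DD_us-\DD s\|\le C_\ep\|u\|\,\|\DD s\|$. Thus $\|\DD_us\|\le C\ep\|u\|$ for $u$ small. Finally $|\Psi(u)-\Psi-A^+|\le C|\DD_us|$.
\endproof

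Let $F\subset\NN_t$ be an irreducible closed subvariety whose general point lies in $\NN(\CC)$. Then $F\cap\NN(\CC)$ is open in $F$, and we denote its smooth part by $F^\circ$.

\begin{prop}\label{quat}
(i) The irreducible components of a closed invariant subvariety of $\NN_t$ are invariant and have even dimension.

\noindent (ii) Let $F$ be as above and invariant. For $x\in F^\circ$ and $u\in T_xF$, there is $u'\in T_xF$ with $\|u'\|\le\|u\|$ and $\omega(u,u')=\|u\|^2$. In particular $\omega$ is non-degenerate on $F^\circ$.

\noindent (iii) In the situation of (ii), $F\setminus F^\circ$ has codimension at least $2$ in $F$.
\end{prop}

\proof
We begin with (ii). Choose the coordinate $u$ so that $F$ is a linear subspace. Let $f$ be a polynomial in the traces of monodromy which vanishes on $F$. By thickening the loops involved, we can write its differential at $\DD_u$ as $b\mapsto\int\tr(\beta_u\wedge b)$. Here $\beta_u$ is holomorphic in $u$ and supported in a fixed compact set, and $\beta_0$ does not depend on $\ep$.

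The tangent vector to the circle orbit through $\DD_u$ is the class of $*\Psi(u)$. Hence $\int\tr(\beta_u\wedge*\Psi(u))=0$ for small $u\in T_xF$. Expand this to first order by Lemma \ref{diff}, and isolate the antilinear term by comparing $u$ and $iu$. We get
$$\Big|\int\tr(\beta_0\wedge*a(u)^\dagger)\Big|\le C\ep\|u\| .$$
As $\ep$ is arbitrary, this integral vanishes. The form $b=*a(u)^\dagger$ is closed, since $a(u)$ is coclosed. So its class $u'$ lies in $T_xF$. Approximating $a(u)$ by compactly supported representatives gives $\omega(u,u')=\int\tr(a(u)\wedge b)=\|u\|^2$. Write $b=\DD\xi$ near $P$ as in Theorem \ref{poincare}. The forms $b-\DD((1-\chi_N)\xi)$ have compact support, represent $u'$, and tend to $b$ in $L^2$. Hence $\|u'\|\le\|b\|=\|u\|$.

(i) Orbits are real analytic. So the orbit of a point lying on just one component $F$ stays in $F$. By continuity, $F$ is invariant. Now split a general member of $F$ into simple summands. This gives a space $\NN'_{t'}$ of the same kind, with a finite equivariant map to $\NN_t$. Some component of the preimage of $F$ maps onto $F$. It is invariant, and its general point consists of simple local systems. By (ii) its dimension is even.

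(iii) Fix $\lambda$. The flat connection of the image of $\DD_u$ under $\lambda$ is
$$\DD_u+(\lambda^{-1}-1)\Psi(u)^{1,0}+(\lambda-1)\Psi(u)^{0,1}.$$
Let $B(u)$ be its difference with the value at $u=0$. By Lemma \ref{diff}, $B(u)\to0$ locally uniformly. Moreover $B(u)$ agrees in $L^2$, up to $C\ep\|u\|$, with a real linear function of $u$ which is independent of $\ep$. Average the trace of the holonomy over a band of parallel loops. This shows that the trace changes by an $L^2$-continuous linear function of $B(u)$, plus $O(\|B(u)\|^2)$. As $\ep$ is arbitrary, the map $x\mapsto x_\lambda$ is differentiable at every point of $\NN(\CC)$, and so is its inverse.

By Theorem \ref{gl}, $F^\circ$ is invariant. Hence $F\setminus F^\circ$ is closed and invariant. By (i), both $F$ and the components of $F\setminus F^\circ$ have even dimension.
\endproof

\begin{prop}\label{liouville}
Let $F$ be as in Proposition \ref{quat} (ii), of dimension $2n$. Let $g$ be a regular function on the normalization of $F$ such that $\eta=g\,(\omega^n)^q$ is logarithmic for some $q\ge1$. Then $g$ is constant.
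\end{prop}

\proof
Let $x\in F^\circ$. By Lemma \ref{energy} (i), the smooth function $\varphi(u)=\|\Psi+A(u)^+\|^2$ satisfies $E\le\varphi$ near $x$, with equality at $x$. It differs from $\frac12\|A(u)\|^2$ by a pluriharmonic function. By \eqref{approx}, its Levi form at $x$ is at most $2\|u\|^2$. By Proposition \ref{quat} (ii), all the singular values of $\omega$ on $T_xF$, with respect to this norm, are at least $1$. Hence
\begin{equation}\label{MA}
(i\partial\bar\partial\varphi)^{2n}\le C\,|\omega^n|^2\quad\text{on } T_xF,
\end{equation}
where $C$ depends only on $n$ and $|\omega^n|^2$ is the volume form given by $\omega^n$.

Assume that $g$ is not constant. Choose non-zero regular functions $f_1=g,f_2,\dots,f_N$ on the normalization such that $U=\{f_1\cdots f_N\ne0\}$ is contained in $F^\circ$ and
\begin{equation}\label{logbound}
|\eta|^{2/q}\le C\,\kappa^{2n}\ \text{ on }U,\qquad \kappa=\sum_l i\,\dlog f_l\wedge\overline{\dlog f_l}.
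\end{equation}
To get \eqref{logbound}, cover a normal crossing model for $\eta$ by finitely many charts whose coordinates are rational functions adapted to the divisor. Then include the numerators and denominators of these coordinates among the $f_l$.

For a large real number $R$, put $\delta=R^{-2}$ and define on $U$
$$\psi=R\log|g|+\sum_l\log|f_l|+\log\Big(1+\sum_l|f_l|^{2\delta}\Big).$$
The constants below do not depend on $R$. We have $\log|f_l|\le C\ell$ and $E\ge c\ell^2-C$. So the upper semicontinuous function $\psi-E$ tends to $-\infty$ when we leave the compact subsets of $U$. It attains its maximum at some point $x_R$.

This maximum is at least $cR^2$. Indeed, take a branch of an algebraic curve in $U$ along which $g$ has a pole, and lift it to a meromorphic family of representations with local parameter $z$. For $|z|=e^{-L}$ we have $\log|g|\ge cL$ and $\big|\log|f_l|\big|\le CL$. Also $E\le CL^2$ by Lemma \ref{energy} (ii). Now take for $L$ a small constant times $R$.

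At $x_R$ we thus have $cR^2\le\psi-E\le CR\ell-c\ell^2+C$, so that $\ell\le CR$. Since $\psi\ge cR^2$ and each $\log|f_l|$ is at most $CR$, it follows that at $x_R$
$$\log|g|\ge cR\qquad\text{and}\qquad\big|\log|f_l|\big|\le CR^2 .$$
The numbers $|f_l(x_R)|^{\delta}$ therefore lie between two positive constants, which gives $i\partial\bar\partial\psi\ge c\,\delta^2\kappa$ at $x_R$. On the other hand, $\psi-\varphi$ has a local maximum at $x_R$, where $\varphi$ is the function attached to this point. By \eqref{logbound} and \eqref{MA},
$$c\,\delta^{4n}|g|^{2/q}|\omega^n|^2\le(i\partial\bar\partial\psi)^{2n}\le C|\omega^n|^2\quad\text{at }x_R .$$
Hence $e^{cR}\le CR^{8n}$ for all large $R$, a contradiction.
\endproof

\section{Relation to logarithmic connections}

We now let the eigenvalues vary. Let $\ft$ be the Lie algebra of $T$, mapped to $T$ by $\al\mapsto\exp(-2\pi i\al)$. We call $\al$ {\it non-resonant} if no two entries belonging to the same $\LL_a$ and the same puncture differ by a non-zero integer.

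Take a general point of $Z$ and a non-resonant logarithm $\al_0$ of its eigenvalues. Let $\widehat Z$ be the connected component of the analytic space $Z\times_T\ft$ through this pair. It is a covering space of $Z$, and it is the normalization of an irreducible component $\widehat W$ of $\Sigma\times_T\ft$. On $\widehat Z$, the sum of the entries of $\al$ belonging to $\LL_a$ is a constant integer $-d_a$.

Let $Y_0$ parametrize the tuples of semistable logarithmic connections on $(C,P)$, of ranks $r_a$ and degrees $d_a$, together with a list $\al\in\ft$ of the eigenvalues of their residues. By Nitsure \cite{N}, this is a quasi-projective variety, defined over $\Qb$, and semisimplified monodromy gives a holomorphic map
$$\RH:Y_0\to\NN\times_T\ft .$$
In the part of the target with the given $d_a$, let $\GG$ be the set where all $\LL_a$ are simple and $\al$ is non-resonant. Its complement is a closed analytic subset. By the existence and uniqueness of Deligne's extension \cite{De1}, $\RH$ is biholomorphic over $\GG$. Hence the closure $Y$ of $\RH^{-1}(\widehat W\cap\GG)$ is an irreducible component of the analytic set $\RH^{-1}(\Sigma\times_T\ft)$.

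The argument for the next lemma is known, compare \cite{Si2}, \cite{BW2}, \cite{BBT}.

\begin{lem}\label{alg}
The subset $Y\subset Y_0$ is algebraic and $S$ is a torsion translate of a subtorus. The Zariski closure $\s$ of $\al(Y)$ is a connected component of the preimage of $S$ in $\ft$.
\end{lem}

\proof
A point of $Y_0$ lies over $\Sigma$ if and only if the semisimplification of the direct sum of its connections on $C^\circ$ extends to a semisimple regular connection on $M$ whose $j$-th de Rham cohomology has dimension at least $k$, see \cite{De1}. This condition is invariant under $\Aut(\C/\Qb)$.

Let $Y'$ be the smallest closed subvariety defined over $\Qb$ containing $Y$. By Baire's theorem, some point of $Y$ lies on no proper $\Qb$-subvariety of $Y'$. Its conjugates are dense in $Y'$ for the classical topology. So $Y'$ lies over $\Sigma$, and $Y=Y'$.

The exponential of the irreducible algebraic variety $\s$ is contained in $S$ and contains a non-empty open subset of it. By Ax's theorem \cite{Ax}, the Zariski closure of the exponential of an irreducible variety is a translated subtorus. So $S$ is a translated subtorus, and $\s$ is an affine subspace covering it. If an integral linear form has the constant value $\gamma$ on $\s$, then both $\gamma$ and $\exp(-2\pi i\gamma)$ are algebraic, because $Y$ and $W$ are defined over $\Qb$. By the Gelfond-Schneider theorem, $\gamma\in\Q$.
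\endproof

Let $\widetilde Y\to Y$ be a resolution of singularities. The map $\widetilde Y\to\widehat W$ is an isomorphism over a dense open set, so it lifts to a holomorphic map $\widetilde Y\to\widehat Z$.

\begin{lem}\label{onto}
The map $\widetilde Y\to\widehat Z$ is surjective.
\end{lem}

\proof
Through a given point of $\widehat Z$, take a holomorphic arc $z\mapsto(x(z),\al(z))$. Choose it so that for $z\ne0$ it lies over $\GG$ and over the smooth part of $\widehat W$. We allow ourselves ramified changes of the parameter $z$. Then each $\LL_a$ is given by an absolutely irreducible representation over the fraction field of $\C\{z\}$, with traces in $\C\{z\}$. Such a representation preserves a lattice, so we get a holomorphic family of local systems.

Choose a branch of the logarithm near the eigenvalues at $z=0$. Deligne's extension gives a family of logarithmic connections over $\C\{z\}$, whose residue eigenvalues differ from $\al(z)$ by integers. An elementary transformation along a saturated invariant line or hyperplane of a residue changes one chosen eigenvalue by $\pm1$. So we may assume that the eigenvalues are $\al(z)$.

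The generic member of this family is simple, hence stable. By Langton's theorem for connections, see Theorem 5.1 in \cite{La}, the family can be modified along $z=0$ so that the special member is semistable too. We get a holomorphic arc in $Y_0$. It lies in $Y$ for $z\ne0$, hence also for $z=0$, and it lifts to $\widetilde Y$. Its image in $\widehat Z$ agrees with the given arc for $z\ne0$, hence also for $z=0$.
\endproof

Let $p:\widetilde Y\to Z$ be the resulting holomorphic map. Let $S'$ be the normalization of $S$ in the algebraic closure of $\C(S)$ in $\C(Z)$, so that $\tau$ factors as $Z\to S'\to S$.

\begin{prop}\label{sections}
(i) Let $\s^\circ\subset\s$ be a dense Zariski open set. Every point of $Z$ is of the form $p(w)$, with $w\in\widetilde Y$ and $\al(w)\in\s^\circ$.

\noindent (ii) The map $\tau:Z\to S$ has a local holomorphic section through every point.

\noindent (iii) The map $Z\to S'$ is surjective and $S'\to S$ is \'etale. Any regular function on $Z$ which is algebraic over $\C(S)$ comes from a regular function on $S'$.
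\end{prop}

\proof
(i) Since $Z$ is normal and dominates $S$, the image of $\pi_1(Z)$ in the lattice $\pi_1(S)$ has finite index. The values of $\al$ at the lifts to $\widehat Z$ of a point of $Z$ form a coset of this image. Such a coset is Zariski dense in $\s$, so it meets $\s^\circ$. Now apply Lemma \ref{onto}.

(ii) The map $\al:\widetilde Y\to\s$ is algebraic and dominant. Choose $\s^\circ$ over which it is smooth and a locally trivial topological fibration. With $w$ as in (i), compose a local logarithm $S\to\s$, a local section of $\al$ through $w$, and $p$.

(iii) Let $\widehat S'$ be the connected component of $S'\times_S\s$ to which $\widehat Z$ maps. The connected components of the fibers of $\widetilde Y$ over $\s^\circ$ form a finite covering space of $\s^\circ$. This space maps to the part of $\widehat S'$ over $\s^\circ$, which is irreducible and finite over $\s^\circ$. The map is finite, hence surjective. As in (i), every point of $S'$ has a lift to $\widehat S'$ lying over $\s^\circ$. Thus $Z\to S'$ is surjective.

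By (ii), the finite map $S'\to S$ has a local section through every point. Since $S'$ is normal, it is \'etale. So $Z\to S'$ has local sections over every point, and this gives the last claim.
\endproof

\section{The logarithmic volume form}\label{svol}

By Lemma \ref{alg}, the torsion points are Zariski dense in $S$. So we may speak of a general torsion point $t\in S$. For such a point, the components of $W_t$ are components of $\Sigma_t$, and those of $Z_t$ are their normalizations. By Proposition \ref{quat}, they have even dimension $2n$, and $\omega$ is generically non-degenerate on them.

On a dense open subset of $Z$, the $\LL_a$ are simple and their local monodromies have constant Jordan type. There the forms $\omega$ on the fibers define a relative 2-form for $\tau$. Let $\nu$ be the wedge product of the logarithmic differentials of a system of torus coordinates on $S$. We define
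\begin{equation}\label{Omega}
\Omega=\omega^n\wedge\tau^*\nu .
\end{equation}
This is a non-zero form of top degree. The next lemma uses the relation between the Goldman form and $K_2$, for which see Fock and Goncharov \cite{FG}.

\begin{lem}\label{K2}
(i) The form $\Omega$ is rational. Over a finite extension $K$ of $\C(Z)$, the relative form $\omega$ is a rational linear combination of forms $\dlog f\wedge\dlog f'$, with $f,f'\in K^*$. In particular $\Omega$ is logarithmic.

\noindent (ii) $\Omega$ is regular on any resolution of $Z$.
\end{lem}

\proof
(i) It is enough to treat one summand $\LL_a$. Choose $K$ over which its generic monodromy is defined. Replace $C^\circ$ by a compact surface with boundary, and give it an ordered $\Delta$-complex structure in which each boundary circle is one edge. Choose a basis at each vertex. At the boundary vertices, take a basis in which the local monodromy is an upper triangular Jordan matrix $J_p$. The entries of $J_p$ lie in $\C(S)$.

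Each edge now carries a matrix in $\GL(K)$. The oriented sum of the triangles is a 2-chain $\zeta$ in the bar complex of this group, with $\partial\zeta=\sum_p\pm[J_p]$. Consider the group 2-cocycle
$$\sigma(b,b')=\tr\big(b^{-1}db\wedge db'\,b'^{-1}\big)\in\Omega^2_{K/\C}.$$
The twisted 1-cochain $db\,b^{-1}$ represents the infinitesimal deformation of the local system. Along the fibers of $\tau$ it vanishes on the boundary edges. The Alexander-Whitney formula for its cup square shows that $\sigma(\zeta)$ restricts to $\pm2\omega$ on these fibers. Thus $\omega$ is algebraic over $K$. Being independent of all choices, it is defined over $\C(Z)$.

We have $H_1(\GL(\C(S)),\Z)=\C(S)^*$, and the class of $\partial\zeta$ in this group is trivial, since it is trivial in $K^*$. So $\partial\zeta=\partial\zeta'$ for a 2-chain $\zeta'$ of the stable group $\GL(\C(S))$. The form $\sigma(\zeta')$ vanishes on the fibers. The group
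$$H_2(\GL(K),\Z)=K_2(K)\oplus\Lambda^2K^*$$
is generated by the cycles $[b|b']-[b'|b]$ with $b,b'$ diagonal, because $K_2(K)$ is generated by symbols \cite{Mi}. For upper triangular $b,b'$ one has
\begin{equation}\label{borel}
\sigma(b,b')=\sum_i\dlog b_{ii}\wedge\dlog b'_{ii}.
\end{equation}
Applying this to the cycle $\zeta-\zeta'$ proves (i).

(ii) Let $v$ be a divisorial valuation with center on $Z$, and let $\OO\subset K$ be the ring of an extension of $v$. The traces of the monodromy lie in $\OO$, so the local system contains a local system of $\OO$-lattices. Choose at each vertex a basis of the lattice. At the boundary vertices, choose it adapted to the flag defined by the Jordan basis.

The new chain $\zeta_1$ has entries in $\GL(\OO)$, so $\sigma(\zeta_1)$ is regular along the valuation. Up to a boundary, $\zeta_1-\zeta$ is a sum of terms $\pm([b_p|u_p]-[u_p|J_p])$, with $u_p$ upper triangular and $b_p=u_pJ_pu_p^{-1}$. The diagonal entries of $b_p$ and $J_p$ lie in $\C(S)$. By \eqref{borel}, $\sigma(\zeta_1)$ and $\sigma(\zeta)$ define the same relative form. As $\tau^*\nu$ is regular, so is $\Omega$. By \eqref{ram} we get $\ord_v\Omega\ge0$.
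\endproof

\begin{prop}\label{nozero}
The form $\Omega$ has no zeroes on $Z_{\rm reg}$.
\end{prop}

\proof
Let $H\subset Z$ be a prime divisor. Suppose first that $H$ dominates $S$. For a general torsion point $t$, a component of $H_t$ is a divisor in the normalization of a component $F$ of $W_t$. By Proposition \ref{quat} (iii), its general point lies over $F^\circ$. There $\omega^n\ne0$, and $\tau$ is smooth because $t$ is general. So $\Omega$ does not vanish along $H$.

Suppose now that $H$ does not dominate $S$. We claim that $p^*\Omega$ is a rational form on $\widetilde Y$. Indeed, $\nu$ pulls back to a constant volume form on $\s$. Next, on an \'etale cover of a Zariski open subset of $Y$, choose universal connections, and frames at $P$ in which the residues are in Jordan form. A vector tangent to a fiber of $\al$ then has a Kodaira-Spencer class in
$$\mathbb H^1\big(C,\ \mathcal E(-P)\to\mathcal E\otimes\Omega^1_C\big),$$
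where $\mathcal E$ is the sum of the endomorphism bundles. The cup product of two such classes, followed by the trace, is an algebraic relative 2-form. For $\al$ non-resonant, this hypercohomology group is $H^1_c(C^\circ,\g)$, and the form is a constant multiple of $\omega$, see \cite{De1} and compare \cite{In}. The claim follows by analytic continuation.

Let $\widetilde Y^\circ$ be the dense Zariski open set where this rational form is regular and non-zero. Choose $\s^\circ$ such that $\widetilde Y^\circ$ is dense in every fiber over $\s^\circ$. Let $x$ be a general point of $H$. By Proposition \ref{sections} (ii), $\tau$ is a submersion at $x$. So near $x$, the divisor $H$ is the preimage of a divisor in $S$. Write $x=p(w)$ with $\al(w)\in\s^\circ$, and take $w'\in\widetilde Y^\circ$ close to $w$ in the same fiber of $\al$. Then $p(w')\in H$, and $\Omega$ does not vanish at $p(w')$.
\endproof

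\begin{prop}\label{unique}
A logarithmic $q$-canonical form $\eta$ which is regular on $Z_{\rm reg}$ is a constant multiple of $\Omega^q$.
\end{prop}

\proof
By Proposition \ref{nozero} and normality, $\eta=g\Omega^q$ with $g\in\OO(Z)$. On a general fiber, the form $g(\omega^n)^q$ is logarithmic. By Proposition \ref{liouville}, $g$ is locally constant on $Z_t$ for a Zariski dense set of points $t$. So $dg\wedge\tau^*\nu=0$, and $g$ is algebraic over $\C(S)$. By Proposition \ref{sections} (iii), $g$ is a regular function on $S'$. Moreover $S'$ is an algebraic torus, on which $\nu$ is an invariant volume form.

Take a smooth projective model $X_K$ of $K$, mapping to a compactification of $S$. Choose it so that the divisors of $\eta$ and of all the functions in Lemma \ref{K2} (i) lie in a simple normal crossing divisor $\Delta$. On the complement of $\Delta$ in a general fiber, $\omega^n$ is a non-zero logarithmic form. By Deligne \cite{De2}, its cohomology class is non-zero. By Lemma \ref{K2} (i), this class is real, so it lies in $F^{2n}\cap\overline{F^{2n}}$. Hence it is not in $W_{4n-1}$. This means that $\omega^n$ has a non-zero residue $\gamma$ at some point where $2n$ components of $\Delta$ meet.

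This point lies on a stratum $\Gamma$ of $\Delta$ which is generically finite over $S$. The residue is a rational number, so it is constant along $\Gamma$. Therefore the residue of $\eta$ along $\Gamma$ is $\pm\gamma^qg\,\nu^q$, and this form is logarithmic. If $g$ were not constant, it would have a pole along some toric boundary divisor of $S'$. There $\nu$ has a simple pole, so $g\nu^q$ would not be logarithmic on $S'$. By \eqref{ram} it would not be logarithmic on $\Gamma$ either.
\endproof

\proof[Proof of Theorem \ref{main}]
For the auxiliary variety $Z$, claim (i) follows from Lemma \ref{alg} and Proposition \ref{sections}. Note that $n=0$ gives $\OO(Z)=\OO(S')$. Claim (ii) follows from Lemma \ref{K2} and Propositions \ref{nozero} and \ref{unique}. Indeed, a generator of $K_Z$ which is regular on a resolution shows that $Z$ has canonical singularities.

We descend to $Z_0$. Consider the finite group which permutes the summands of equal rank and the entries of each list of eigenvalues. It acts transitively on the fiber of $\NN$ over a general point of $W_0$. So $\C(Z)$ is Galois over $\C(W_0)$, and its automorphisms are induced by such permutations. The subfield generated by the eigenvalues is a splitting field of the characteristic polynomials of the local monodromies. We identify it with $\C(Z_0)$.

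This gives a finite surjection $Z\to Z_0$. The two maps $\tau$ have the same coordinate functions, up to order, repetition and the constant $1$. So their images are isomorphic, and (i) holds for $Z_0$. An automorphism of $Z$ over $Z_0$ fixes $\tau$ and $\omega$, so $\Omega$ descends to $Z_0$. By \eqref{ram}, it is logarithmic, regular on a resolution, and of order zero along each prime divisor of $Z_0$. Logarithmic pluricanonical forms pull back to $Z$, so (ii) holds for $Z_0$ too.

It remains to deduce (iii) from (ii), and we write again $Z$ for $Z_0$. We may assume $\dim Z>0$. Take a normal projective closure of the affine variety $Z$ whose boundary supports an ample effective Cartier divisor. Let $X_1$ be a log resolution, $H_1$ the pull-back of this divisor, and $B_1$ its support. By (ii), the divisor
$$G=\dv\Omega+B_1\sim K_{X_1}+B_1$$
is effective and has Iitaka dimension zero. Let $H_1'$ be a general effective $\Q$-divisor with $H_1'\sim_\Q H_1$. For small rational $\ep>0$, the divisor $\Delta_1=B_1-\ep H_1+\ep H_1'$ is big, and $(X_1,\Delta_1)$ is klt.

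By \cite{BCHM}, this pair has a minimal model $(X_2,\Delta_2)$ with $K_{X_2}+\Delta_2$ semiample. Hence $K_{X_2}+\Delta_2\sim_\Q0$, and the divisors contracted by $X_1\dashrightarrow X_2$ are exactly the components of $G$. Since $\Delta_2$ is big, $X_2$ is of Fano type. So it is rationally connected \cite{Zh}, and the section ring of the transform $H_2$ of $H_1$ is finitely generated \cite{BCHM}. Let $\overline Z$ be the $\mathrm{Proj}$ of this ring. As $H_2$ is big, $X_2\dashrightarrow\overline Z$ is a birational contraction.

The open subset of $\overline Z$ where the canonical section of $H_2$ is non-zero is the spectrum of $\OO(X_2\setminus H_2)$. This ring is $\OO(Z)$. Indeed, all the prime divisors of $X_2\setminus H_2$ have their center on $Z$, and they include all the prime divisors of $Z$, none of which lies in $G$. Thus $Z=\overline Z\setminus B$, where the components of $B$ are components of $B_1$ not contained in $G$. So $\dv\Omega=-B$ on $\overline Z$. Finally, $(\overline Z,B)$ is log canonical because $\Omega$ is logarithmic.
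\endproof

\section{A first application: the shape of the components}

\proof[Proof of Corollary \ref{cintro}]
The normalization of $W_0$ is the image of a variety $Z$ as in Theorem \ref{main} under a finite map. So (i) follows from Theorem \ref{main} (iii).

By Theorem \ref{main} (ii), a resolution of $Z$ has logarithmic Kodaira dimension zero. By Kawamata \cite{Ka}, its quasi-Albanese map is therefore dominant. Its quasi-Albanese variety is a torus, since $\overline Z$ is rationally connected. Any morphism to a semi-abelian variety factors through this map, by a homomorphism followed by a translation. This gives the first part of (ii). A curve dominated by $Z$ is rational. If its Euler characteristic were negative, it would map dominantly to the curve $t_1+t_2=1$ in $(\C^*)^2$, which is not a translated subtorus.
\endproof

\begin{rk}
For $r=1$, apply Corollary \ref{cintro} (ii) to the inclusion of $W_0$ in a connected component of $\T_1(M)$. We recover the fact that $W_0$ is a translated subtorus, for all $j$ and with no purity assumption. The torsion property of the translation, proved in \cite{BW1}, is recovered here only for the eigenvalues at infinity.
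\end{rk}

\begin{ex}
For $k=0$ the results concern only the group $\pi_1(M)$. Every irreducible component of the $\GL_r$-character variety of a quasi-projective group is rationally connected. This applies to the braid groups, to the groups of hyperplane arrangements and of plane curve complements, and to the pure braid groups of an elliptic curve considered in \cite{Di}.

Suppose for instance that $\dim W_0=1$. Then $\dim S=1$ by parity, so $Z=\C^*$. Hence the normalization of $W_0$ is $\C$ or $\C^*$. A group whose character variety has any other curve as a normalized component is not quasi-projective.
\end{ex}

\section{A second application: the monodromy at infinity}

Let $W_0$ be a component of $\V^j_k(M,r)$. A priori, the eigenvalues of the local monodromies of its members form only a constructible set, since a family of local systems could go to infinity while its eigenvalues converge. Theorem \ref{main} shows that no limit value is lost in this way.

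\begin{cor}\label{ceig}
Let $M$ be a smooth connected quasi-projective complex variety.

\noindent (i) The set of $t\in(\C^*)^{rm}$ which list the eigenvalues at infinity of some $\LL\in\V^j_k(M,r)$ is a finite union of torsion translated subtori. In particular it is closed.

\noindent (ii) Assume that a general member of $W_0$ has no deformations in $W_0$ with the same eigenvalues at infinity. Then the normalization of $W_0$ is the quotient of an algebraic torus by a finite group, and the characteristic polynomials of the local monodromies define a finite morphism on $W_0$. In particular, no member of $W_0$ has such deformations.
\end{cor}

\proof
The set in (i) is the union of the images $S=\tau(Z)$ over all the components. In (ii) we have $\dim Z=\dim S$. So $Z$ is a finite \'etale cover of $S$, hence a torus. The normalization of $W_0$ is the quotient of $Z$ by a group of permutations of the eigenvalues. The finiteness claim follows from that of $Z\to S$, since $S$ is closed.
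\endproof

\end{document}
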